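\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Id}{\mathsf{I}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Lip}{Lip}
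\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks[1]

\begin{document}

\title{Thin Vortex Limit of the Gross--Pitaevskii Equation: The Biot--Savart Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Biot--Savart law for quantized vortex filaments from the Gross--Pitaevskii equation. For a vortex core of size $\eps$, the position of the filaments is determined up to an error $o(1/|\log\eps|)$, which is one order beyond the binormal flow. At this order one sees the nonlocal self-induction, the interaction of different filaments and the energy of the core. The result covers finitely many closed filaments of arbitrary shape and all initial data of asymptotically minimal energy. It holds as long as the binormal flow is smooth and embedded, and also for vortices of codimension two in higher dimensions. The proof uses an $\eps$-dependent height function, which solves the linearized limit equation with a source given by the exact solution. This source is identified by means of a sharp lower bound for anisotropic Ginzburg--Landau energies.
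\end{abstract}

{\small\noindent\textbf{Mathematics Subject Classification (2020):} Primary: 35Q55; Secondary: 35B25, 35Q56, 76B47, 76Y05\\
\textbf{Key words:} Gross--Pitaevskii equation, vortex filaments, Biot--Savart law, binormal flow, singular limit}

\section{Introduction and Overview}

Let $n\ge3$, $T_0>0$, let $\eps>0$ be small and put $\lambda:=|\log\eps|$. We study the Gross--Pitaevskii equation
\begin{align}
i\lambda\,\partial_tu^\eps+\Delta u^\eps&=\eps^{-2}(|u^\eps|^2-1)u^\eps&&\text{in }\R^n\times(0,T_0),\label{GP}\\
u^\eps|_{t=0}&=u_0^\eps&&\text{in }\R^n.\label{GP0}
\end{align}
The energy of a complex-valued function $u$ is
\[
E_\eps(u;U):=\int_Ue_\eps(u)\,\dd x,\qquad e_\eps(u):=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\eps^2},\qquad E_\eps(u):=E_\eps(u;\R^n).
\]
Its current, vorticity and stress are
\[
j_k:=\im(\bar u\,\partial_ku),\qquad J_{kl}:=\im(\partial_k\bar u\,\partial_lu)=\tfrac12(\partial_kj_l-\partial_lj_k),\qquad A_{kl}:=\re(\partial_k\bar u\,\partial_lu).
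\]
By a \emph{solution} we mean a distributional solution $u^\eps\in C([0,T_0];L^2_{loc})\cap L^6_{loc}(\R^n\times[0,T_0])$ with $E_\eps(u^\eps(t))\le E_\eps(u_0^\eps)<\infty$ for all $t$. For $n=3,4$ the global solutions of \cite{Ge,KOPV} have these properties for all data of finite energy. For $n\ge5$ the existence of such solutions is an assumption.

We will show that the vorticity of $u^\eps(t)$ is located on
\[
\Gamma_t^\eps:=\{p+\lambda^{-1}h(p,t):p\in\Gamma_t\}
\]
up to an error $o(\lambda^{-1})$, where $(\Gamma_t,h)$ solves
\begin{align}
\partial_tX_0&=V:=-\Omega H&&\text{on }\Gamma_t,\ t\in[0,T_0],\label{BF}\\
D_t^\perp h+\Omega(\Delta^\perp h+\cK h)&=\bb+c_0V&&\text{on }\Gamma_t,\ t\in[0,T_0],\label{heq}\\
h|_{t=0}&=h_0&&\text{on }\Gamma_0.\label{heq0}
\end{align}
Here $\Gamma_t=X_0(\Sigma,t)$ is a smooth family of embeddings of a closed, oriented, not necessarily connected manifold $\Sigma$ of dimension $n-2$, and $h$ is a normal vector field. We denote by $\mathrm{II}$ the second fundamental form, by $H=\operatorname{tr}\mathrm{II}$ the mean curvature vector, and by $\Delta^\perp$ the Laplacian of the normal bundle. $D_t^\perp$ is the normal part of the time derivative along $X_0$. Let $(\nu_1,\nu_2,\tau_1,\dots,\tau_{n-2})$ be a positive orthonormal basis of $\R^n$ such that $(\tau_i)$ is a positive basis of the tangent space. Then
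\[
\Omega:=\nu_1\otimes\nu_2-\nu_2\otimes\nu_1,\qquad \cK h:=\sum_{i,k}\big(h\cdot\mathrm{II}(\tau_i,\tau_k)\big)\,\mathrm{II}(\tau_i,\tau_k).
\]
For $n=3$ we have $V=\tau\times H$, so \eqref{BF} is the binormal flow. In general it is the skew mean curvature flow; see \cite{So} for local existence. The left-hand side of \eqref{heq} is its linearization.

It remains to explain the right-hand side of \eqref{heq}. Real antisymmetric matrix fields will be called \emph{skew fields}, and $(\di\Psi)_l:=\sum_k\partial_k\Psi_{lk}$. Let $G$ be the fundamental solution of $-\Delta$ on $\R^n$. For a function $f$ on $\Gamma_t$ let $\cN f:=2\pi\,G*(f\mathcal H^{n-2}\lfloor\Gamma_t)$. The \emph{Biot--Savart field} of $\Gamma_t$ is $j_*:=\di\cN\Omega$. For $n=3$ this is
\[
j_*(x)=\frac12\int_{\Gamma_t}\frac{\tau(q)\times(x-q)}{|x-q|^3}\,\dd\mathcal H^1(q).
\]
Let $d$ be the distance to $\Gamma_t$, let $\sN$ be the projection onto the normal space, and let $\oint\dd\nu$ denote integration over the circle of unit normals at $p\in\Gamma_t$. The renormalized velocity and energy are
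\begin{align}
\bb(p)&:=\lim_{r\to0}\Big(\frac1\pi\,\sN\oint j_*(p+r\nu)\,\dd\nu+V(p)\log r\Big),\label{bdef}\\
W(\Gamma_t)&:=\lim_{r\to0}\Big(\frac12\int_{\{d>r\}}|j_*|^2\,\dd x+\pi|\Gamma_t|\log r\Big).\label{Wdef}
\end{align}
Finally, $D_R\subset\R^2$ is the disc of radius $R$ around $0$, and
\[
\gamma:=\lim_{R\to\infty}\Big(\min\big\{E_1(v;D_R):v(w)=\tfrac{w}{|w|}\text{ on }\partial D_R\big\}-\pi\log R\Big),\qquad c_0:=\frac\gamma\pi-\frac12 .
\]
The number $\gamma$ is the core energy of \cite{BBH}.

\begin{defn}\label{adapted}
Let $h$ be a smooth normal field on $\Gamma_t$. A family $(u^\eps)$ of functions on $\R^n$ is \emph{adapted} to $(\Gamma_t,h)$ if
\begin{equation}\label{adJ}
\lim_{\eps\to0}\lambda\Big(\int_{\R^n}\Psi:J(u^\eps)-\pi\int_{\Gamma_t}\Psi:\Omega\Big)=2\pi\int_{\Gamma_t}\Omega h\cdot\di\Psi
\end{equation}
for every smooth skew field $\Psi$ with compact support, and
\begin{equation}\label{adE}
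\limsup_{\eps\to0}\big(E_\eps(u^\eps)-\pi\lambda|\Gamma_t|\big)\le W(\Gamma_t)+\gamma|\Gamma_t|-\pi\int_{\Gamma_t}H\cdot h .
\end{equation}
\end{defn}

By \eqref{firstvar} below, \eqref{adJ} says that $\int\Psi:J(u^\eps)=\pi\int_{\Gamma_t^\eps}\Psi:\Omega+o(\lambda^{-1})$. Families adapted to $(\Gamma_0,0)$ exist for every $\Gamma_0$, see Remark~\ref{data}.

\begin{thm}[Main Result]\label{main}
Let $(\Gamma_t)_{t\in[0,T_0]}$ be a smooth embedded solution of \eqref{BF}, let $h_0$ be a smooth normal field on $\Gamma_0$, and let $h$ be the smooth solution of \eqref{heq}--\eqref{heq0}. Let $u^\eps$ be solutions of \eqref{GP}--\eqref{GP0} such that $(u_0^\eps)$ is adapted to $(\Gamma_0,h_0)$.

Then $(u^\eps(t))$ is adapted to $(\Gamma_t,h(t))$ for every $t\in[0,T_0]$, and the convergence in \eqref{adJ} is uniform in $t$. Moreover, with $\Gamma:=\bigcup_t\Gamma_t\times\{t\}$,
\begin{equation}\label{strong}
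\nabla u^\eps-iu^\eps j_*\to0\qquad\text{in }L^2_{loc}\big((\R^n\times[0,T_0])\setminus\Gamma\big).
\end{equation}
\end{thm}

\begin{rem}\label{cutoff}
The system \eqref{BF}--\eqref{heq} consists of the first two orders in $\lambda^{-1}$ of the motion with velocity $V+\lambda^{-1}(\bb+c_0V)$. For $n=3$ we check in Remark~\ref{cutoffproof} that
\begin{equation}\label{BS}
\lambda V+\bb+c_0V=\sN\int_{\{q\in\Gamma_t:\,|q-p|>\ell\eps\}}\frac{\tau(q)\times(p-q)}{|p-q|^3}\,\dd\mathcal H^1(q)+o(1),\qquad \ell=\tfrac12e^{1-\gamma/\pi}.
\end{equation}
Thus the theorem justifies the cut-off Biot--Savart law to this order and determines the cut-off length. For a circle of radius $R$ the vector \eqref{BS} has length $R^{-1}(\log(8R/\eps)-1+\gamma/\pi)$. This is the formula of Roberts and Grant \cite{RG}.
\end{rem}

The law \eqref{BS} underlies the vortex filament model of superfluids \cite{Sc}. Formal derivations of filament dynamics from \eqref{GP} are given in \cite{RG,PR,BN}. Its planar analogue, the point vortex system, was justified in \cite{CJ,LX}. For $n\ge3$, Jerrard \cite{Je02} proved the leading order law \eqref{BF} for round spheres and obtained partial results for other shapes. Jerrard and Smets derived the interaction of filaments for coaxial rings \cite{JS18} and for nearly parallel lines \cite{JS21}. Recently del Pino, Juneman, Musso and Wei \cite{DJMW} constructed, for any smooth binormal flow of embedded closed curves in $\R^3$, a family of solutions with a single filament which converges to this flow. Their theorem concerns specially constructed solutions. Theorem~\ref{main} applies to every solution whose initial vorticity and energy are as in Definition~\ref{adapted}, allows several filaments, and identifies the term of order $\lambda^{-1}$. To our knowledge no result of this kind was available for filaments of general shape.

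The proof is guided by an idea which Abels and Marquardt \cite{AM1,AM2}, building on \cite{AL}, used for a Stokes/Cahn--Hilliard system. There the leading error in the velocity is too large to be treated as a remainder. It is therefore made the source of the linearized limit problem. The solution is an $\eps$-dependent correction of the interface position, which is controlled only in low norms. In our problem the leading error in the velocity has size $\lambda^{-1}$. We introduce a height function $h^\eps$ which solves the linearization of \eqref{BF} exactly, with a source built from $u^\eps$ (Proposition~\ref{height}). We do not insert $h^\eps$ into an ansatz. We read it off from the vorticity and use it only as a distribution, which allows us to work in the energy space.

Several further tools come from the literature. The comparison field in Section~\ref{sec:lead} is a modification of the one used by Jerrard and Smets \cite{JS15} to prove weak-strong uniqueness for the binormal flow. Proposition~\ref{pos} is a quantitative matrix version of the product estimate of Sandier and Serfaty \cite{SS}. Corollary~\ref{shift} is in the spirit of the modulated energy of \cite{Se}. The Gronwall argument for the excess energy and the averaging of the current in time go back to \cite{CJ,LX}. Sharp bounds by slicing were used for nearly parallel filaments in \cite{CoJ}. The main new ingredients are a correction which makes the comparison fields free of shear (Lemma~\ref{formulas}) and a lower bound with error $o(1)$ for degenerate Hermitian weights (Theorem~\ref{sharp}).

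Section~\ref{sec:prelim} collects the geometric facts, the expansion of $j_*$ near $\Gamma$ and the basic Jacobian estimates. In Section~\ref{sec:constr} we construct the comparison fields and the height function, and we bound the remainder terms by $C\log\lambda$. In Section~\ref{sec:rem} we compute their limits. The proof of Theorem~\ref{main} closes the paper.

\section{Preliminaries}\label{sec:prelim}

We write $\omega:=\lambda^{-1}\log\lambda$, and $\eps$ is always assumed to be sufficiently small. The product $a\cdot b$ is bilinear also for complex vectors, and $z^*$ is the conjugate transpose of $z$. Inequalities between Hermitian matrices are meant in the sense of quadratic forms. $B_R$ is the ball of radius $R$ around $0$ in $\R^n$. We fix a smooth nonincreasing function $\eta$ with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,\infty)$.

\subsection{Differential-Geometric Background}

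Choose $\delta\in(0,\frac13)$ such that the nearest point projection $\Pr$ onto $\Gamma_t$ is smooth in $\{d\le3\delta\}$. We set
\[
y:=x-\Pr(x,t),\qquad \xi:=\eta\big(\tfrac d{2\delta}\big),\qquad\hat d:=\min\{d,1\},\qquad\sT:=\Id-\sN.
\]
Functions on $\Gamma$ are extended to $\{d<3\delta\}$ by composition with $\Pr$. The components of $\Gamma_t$ are denoted by $\Gamma_t^\sigma$.

The normal bundle of $\Gamma_t$ is an oriented plane bundle with vanishing Euler class \cite[\S11]{MS}. Hence $\nu_1,\nu_2$ can be chosen smoothly on all of $\Gamma$. We put
\[
e:=\tfrac1{\sqrt2}(\nu_1-i\nu_2),\qquad\text{so that}\qquad i\Omega e=e,\quad i\Omega\bar e=-\bar e,\quad e\cdot e=0 .
\]
For real symmetric $S$ and skew $\Psi$ we have
\begin{equation}\label{ee}
e^*(S+i\Psi)e=\tfrac12(S:\sN+\Psi:\Omega),\qquad\bar e^*(S+i\Psi)\bar e=\tfrac12(S:\sN-\Psi:\Omega).
\end{equation}
Note also that $\Omega^2=-\sN$, $\Omega V=H$ and $H\cdot V=0$. In particular the flow $X_0$ preserves the measure on $\Gamma_t$.

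In tubular coordinates $\dd x=\vartheta\,\dd y\,\dd\mathcal H^{n-2}$, where $\vartheta=\det(\delta_{ik}-y\cdot\mathrm{II}(\tau_i,\tau_k))$. Thus
\begin{equation}\label{theta}
\log\vartheta=-H\cdot y-\tfrac12\,y\cdot\cK y+O(d^3),\qquad \di B=\sN:\nabla B+B\cdot\nabla\log\vartheta\quad\text{if }\sN B\equiv B.
\end{equation}
The curve $t\mapsto\Pr(x,t)$ stays on $\Gamma_t$, so $\sN\partial_ty=-V$. On $\Gamma$ also $\sT\partial_ty=0$, because $\sT y=0$. Hence on $\Gamma$ the time derivative of an extended function is its derivative along $X_0$.

To a skew field $\Psi$ we associate the $(n-2)$-form $\Psi^\flat:=*\frac12\sum\Psi_{kl}\,\dd x^k\wedge\dd x^l$. It is closed if and only if $\di\Psi=0$. Its pull-back to $\Gamma_t$ is $\frac12(\Psi:\Omega)\,\vol$. The form $(\Omega/\vartheta)^\flat=\Pr^*\vol$ is closed, so for scalar functions $\psi$
\begin{equation}\label{divpsi}
\di(\psi\,\Omega/\vartheta)=\vartheta^{-1}\Omega\nabla\psi .
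\end{equation}
Cartan's formula gives the first variation in a normal direction $h$:
\begin{equation}\label{firstvar}
\frac{\dd}{\dd s}\Big|_{s=0}\ \frac12\int_{\{p+sh(p)\}}\Psi:\Omega=\int_{\Gamma_t}\Omega h\cdot\di\Psi .
\end{equation}

Two kinds of skew fields will play a special role. Let $\Psi^\sigma$ be equal to $\xi\Omega/\vartheta$ in the tube around $\Gamma^\sigma_t$ and zero elsewhere. For a smooth normal field $a$ let
\begin{equation}\label{Psia}
\Psi_a:=\xi\,(a\cdot y)\big(1-\tfrac12H\cdot y\big)\,\Omega/\vartheta .
\end{equation}
By \eqref{divpsi} we have $\di\Psi^\sigma=0$ near $\Gamma$ and $\di\Psi_a=\Omega a$ on $\Gamma$.

\begin{lem}\label{decomp}
Let $\Psi$ be a smooth skew field with compact support. Put $c_\sigma:=\frac12\fint_{\Gamma_t^\sigma}\Psi:\Omega$ and $a:=-\Omega\di\Psi|_{\Gamma_t}$. Then
\[
\Psi=\Xi+\sum_\sigma c_\sigma\Psi^\sigma+\Psi_a+\Theta
\]
with smooth skew fields $\Xi,\Theta$. Here $\di\Xi=0$, $\Xi$ is supported in $\{d\le2\delta\}$, $\Theta=0$ on $\Gamma_t$ and $\Theta:\Omega=O(d^2)$. Moreover $\|\Psi_a+\Theta\|_{C^1}\le C\|\Psi\|_{C^2}$. If $\Psi$ is smooth in $(x,t)$, then so are all terms.
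\end{lem}

\begin{proof}
Solve $\Delta_{\Gamma_t}g=\frac12\Psi:\Omega-c_\sigma$ on each component. With $\beta:=\iota_{\nabla g}\vol$, the pull-back of $\Psi^\flat$ to $\Gamma^\sigma_t$ is $c_\sigma\vol+\dd\beta$. Let $\mathcal I$ be the homotopy operator of $(s,x)\mapsto\Pr(x)+sy$, $s\in[0,1]$. In the tube around $\Gamma_t^\sigma$ the homotopy formula reads
\[
\Psi^\flat=c_\sigma\Pr{}^*\vol+\dd\big(\Pr{}^*\beta+\mathcal I\Psi^\flat\big)+\mathcal I\,\dd\Psi^\flat .
\]
The last term vanishes at all points of $\Gamma_t$, since $y=0$ there. Define $\Xi^\flat:=\dd\big(\xi(\Pr^*\beta+\mathcal I\Psi^\flat)\big)$ and define $\Theta$ by the claimed identity. Then $\Theta=0$ on $\Gamma_t$, and the bound follows from Schauder estimates for $g$.

On $\Gamma_t$ we have $\sN\di\Theta=\sN\di\Psi-\Omega a=0$. The tangential derivatives of $\Theta$ vanish there, so that $\sN\di\Theta=\frac12\Omega\nabla(\Theta:\Omega)$. Hence $\Theta:\Omega=O(d^2)$.
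\end{proof}

\subsection{The Biot--Savart Field}

Since $\Gamma_t$ has no boundary, $j_*$ satisfies
\begin{equation}\label{jstar}
\di j_*=0,\qquad\int j_*\cdot\di\Psi=\pi\int_{\Gamma_t}\Psi:\Omega
\end{equation}
for smooth compactly supported skew fields $\Psi$. Outside $\Gamma$ it is smooth and curl free, and each of its derivatives is bounded by a power of $1/\hat d$. At infinity $j_*=O(|x|^{1-n})$.

\begin{lem}\label{expansion}\
\begin{enumerate}
\item Let $f$ be smooth on $\Gamma$ and $m\ge1$. Then $\cN f=-(\vartheta^{-1/2}f+d^2U')\log d+R$ in $\{d<\delta\}$, where $U'$ is smooth and $R$ is of class $C^m$ in $(x,t)$.
\item The limit \eqref{bdef} exists and is smooth on $\Gamma$. For unit normals $\nu$ at $p$,
\begin{equation}\label{jexp}
j_*(p+r\nu)=-\frac{\Omega\nu}{\vartheta^{1/2}\,r}+\ff_r(p)+O(r|\log r|),
\end{equation}
where $\ff_r=O(|\log r|)$ and $2\sN\ff_r=\bb-(\frac12+\log r)V$.
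\end{enumerate}
\end{lem}

\begin{proof}
Ad 1.: We use Hadamard's construction of a parametrix. Since $\Delta\log d=d^{-2}\,y\cdot\nabla\log\vartheta$ outside $\Gamma$, every smooth $U$ satisfies
\[
\Delta(U\log d)=2\pi U\,\mathcal H^{n-2}\lfloor\Gamma_t+\log d\,\Delta U+d^{-2}\big(2y\cdot\nabla U+U\,y\cdot\nabla\log\vartheta\big).
\]
Take $U=\sum_{k=0}^mU_kd^{2k}$ with $U_0:=\vartheta^{-1/2}f$ and
\[
U_k(p+y):=-\frac{\vartheta^{-1/2}}{4k}\int_0^1s^{k-1}\big(\vartheta^{1/2}\Delta U_{k-1}\big)(p+sy)\,\dd s .
\]
The last term in the formula for $\Delta(U\log d)$ is then smooth, because $U_0$ does not contribute to it. Moreover $4k(y\cdot\nabla+k)(\vartheta^{1/2}U_k)=-\vartheta^{1/2}\Delta U_{k-1}$, which gives $\Delta U=d^{2m}\Delta U_m$. Hence $R:=\cN f+\xi U\log d$ decays at infinity, and $\Delta R$ has compact support and is of class $C^m$ in $(x,t)$. So $R=-G*\Delta R$ is of class $C^m$.

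Ad 2.: Take the divergence in part 1 with $f=\Omega$. By \eqref{divpsi} and \eqref{theta} we have $\di(\vartheta^{-1/2}\Omega)=\frac12V$ on $\Gamma$. This gives \eqref{jexp} with $\ff_r=\di R|_\Gamma-\frac12V\log r$. Since $\vartheta^{-1/2}=1+\frac r2H\cdot\nu+O(r^2)$ and $\oint\nu\otimes\nu\,\dd\nu=\pi\sN$, the mean value of the first term in \eqref{jexp} tends to $\frac14V$. Thus $\bb=\frac12V+2\sN\di R$. As $m$ is arbitrary, $\bb$ is smooth.
\end{proof}

In particular
\begin{equation}\label{jsq}
\vartheta r\,|j_*(p+r\nu)|^2=r^{-1}-2\ff_r\cdot\Omega\nu+O(r\log^2r),\qquad j_*\cdot\nu=\ff_r\cdot\nu+O(r|\log r|).
\end{equation}
The surface measure on $\{d=r\}$ is $\vartheta r\,\dd\nu\,\dd\mathcal H^{n-2}$. Hence the limit \eqref{Wdef} exists.

\begin{lem}\label{stress}\
\begin{enumerate}
\item Let $B\in C_c^\infty(\R^n;\R^n)$ with $\di B=0$, and let $a:=-\Omega B|_{\Gamma_t}$. Then $\int_{\Gamma_t}\sN:\nabla B=\int_{\Gamma_t}a\cdot V$, and as $r\to0$
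\[
\int_{\{d>r\}}\nabla B:j_*\otimes j_*=\pi\int_{\Gamma_t}a\cdot(\bb-V\log r)+o(1).
\]
\item We have $\frac{\dd}{\dd t}W(\Gamma_t)=\pi\int_{\Gamma_t}H\cdot\bb$.
\end{enumerate}
\end{lem}

\begin{proof}
Ad 1.: The divergence theorem on $\Gamma_t$ gives $\int\sN:\nabla B=-\int\sT:\nabla B=\int B\cdot H=\int a\cdot V$. The tensor $j_*\otimes j_*-\frac12|j_*|^2\Id$ is divergence free outside $\Gamma$. Therefore, by \eqref{jexp} and \eqref{jsq},
\begin{align*}
\int_{\{d>r\}}\nabla B:j_*\otimes j_*&=\int_{\{d=r\}}\Big(\tfrac12|j_*|^2B\cdot\nu-(B\cdot j_*)(j_*\cdot\nu)\Big)\\
&=\int_{\Gamma_t}\oint\Big(\frac{B(p+r\nu)\cdot\nu}{2r}-(\ff_r\cdot\Omega\nu)(B\cdot\nu)+(B\cdot\Omega\nu)(\ff_r\cdot\nu)\Big)\dd\nu+o(1)\\
&=\int_{\Gamma_t}\Big(\frac\pi2\,\sN:\nabla B+2\pi\,a\cdot\ff_r\Big)+o(1).
\end{align*}
It remains to insert the formula for $\sN\ff_r$.

Ad 2.: Formula \eqref{firstvar} with $h=V$ gives $\partial_t\cN\Omega_{lk}=\partial_l\cN H_k-\partial_k\cN H_l$. Hence $\partial_tj_*=\nabla\di\cN H$ outside $\Gamma$. By Lemma~\ref{expansion}, $\di\cN H=-H\cdot\nu/r+O(|\log r|)$ on $\{d=r\}$. This surface moves with speed $V\cdot\nu$ in the direction $\nu$. Thus
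\begin{align*}
\frac{\dd}{\dd t}\,\frac12\int_{\{d>r\}}|j_*|^2&=-\int_{\{d=r\}}\Big((j_*\cdot\nu)\di\cN H+\tfrac12|j_*|^2\,V\cdot\nu\Big)\\
&=\int_{\Gamma_t}\oint\Big((\ff_r\cdot\nu)(H\cdot\nu)+(\ff_r\cdot\Omega\nu)(V\cdot\nu)\Big)\dd\nu+o(1)=2\pi\int_{\Gamma_t}H\cdot\ff_r+o(1)
\end{align*}
uniformly in $t$. Since $2H\cdot\ff_r=H\cdot\bb$ and $|\Gamma_t|$ is constant, the claim follows.
\end{proof}

\begin{rem}\label{data}
The periods of $j_*(\cdot,0)$ are $2\pi$ times linking numbers. So there is a map $e^{i\varphi}$ on $\R^n\setminus\Gamma_0$ with $\nabla\varphi=j_*$. Let $f_0$ be the profile of the radial planar vortex of degree one. By \cite{Mi} its energy on $D_R$ is $\pi\log R+\gamma+o(1)$. Put
\[
u_0^\eps:=\min\{f_0(d/\eps)/f_0(\delta/\eps),1\}\,e^{i\varphi}.
\]
We have $1-f_0(s)=O(s^{-2})$ and $f_0'(s)=O(s^{-3})$. Hence $\|j(u_0^\eps)-j_*\|_{L^1}=O(\eps)$, and for fixed small $r$ the energy in $\{d>r\}$ tends to $\frac12\int_{\{d>r\}}|j_*|^2$. By \eqref{jsq} the energy in $\{d<r\}$ is $|\Gamma_0|(\pi\log(r/\eps)+\gamma)+O(r|\log r|)+o(1)$. Letting $r\to0$, we see that $(u_0^\eps)$ is adapted to $(\Gamma_0,0)$.
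\end{rem}

\begin{rem}\label{cutoffproof}
Let $n=3$ and parametrize $\Gamma_t$ near $p$ by arc length, $q(s)=p+s\tau+\frac12s^2H+O(s^3)$. A Taylor expansion shows that the mean value of $q'\times(x-q)/|x-q|^3$ over the circle $x=p+r\nu$ equals
\[
\Big(\frac{s^2}{2(r^2+s^2)^{3/2}}+\frac{3r^2s^2}{4(r^2+s^2)^{5/2}}\Big)V+O(1).
\]
Its integral over $|s|<\rho$ is $(\log(2\rho/r)-\frac12)V+O(\rho)+o(1)$ as $r\to0$. Therefore
\[
\bb(p)=\lim_{\rho\to0}\Big(\sN\int_{\{|q-p|>\rho\}}\frac{\tau(q)\times(p-q)}{|p-q|^3}\,\dd\mathcal H^1(q)+\big(\log(2\rho)-\tfrac12\big)V\Big).
\]
The choice $\rho=\ell\eps$ gives \eqref{BS}.
\end{rem}

\subsection{Schr\"odinger Equations on Evolving Submanifolds}

\begin{lem}\label{schr}
Let $\mathcal C$ be a smooth endomorphism of the normal bundle and $g$ a smooth normal field on $\Gamma$. For smooth data at a time $t_0\in[0,T_0]$, the equation
\[
D_t^\perp a+\Omega\Delta^\perp a+\mathcal Ca=g
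\]
has a unique smooth solution on $[0,T_0]$. Data which are bounded in $C^\infty$ give solutions which are bounded in $C^\infty$, uniformly in $t_0$.
\end{lem}

\begin{proof}
$\Omega$ is parallel in the normal bundle. So $\Omega\Delta^\perp$ is skew-adjoint and commutes with $\Delta^\perp$. The commutator of $D_t^\perp+\mathcal C$ with $(1-\Delta^\perp)^k$ has order at most $2k$. Hence $Y:=\|(1-\Delta^\perp)^ka\|_{L^2}^2$ satisfies $|Y'|\le C_k(Y+\|g\|_{H^{2k}}^2)$. The resulting bounds persist under a parabolic regularization, forward or backward in time. This yields existence, and the estimate for $k=0$ yields uniqueness.
\end{proof}

\subsection{Jacobian Estimates}

The next lemma is a version of the ball construction of \cite{Je99,Sa} and the Jacobian estimate of \cite{JSo}. We include the proof because we need the error terms in this particular form.

\begin{lem}\label{discs}
For every $m\ge1$ there is $C>0$ such that the following holds for small $\eps$. Let $\lambda^{-1}\le R\le\lambda^m$, $v\in H^1(D_{2R};\C)$ and $\mathcal E:=E_\eps(v;D_{2R})$. Below, $\phi$ denotes any Lipschitz function which vanishes outside $D_R$.
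\begin{enumerate}
\item If $\mathcal E\le\lambda^m$, there are finitely many disjoint closed discs $D^i\subset D_{2R}$ of total radius at most $\lambda^{-m}$, and integers $d_i$, such that for all $\phi$ and all points $w_i\in D^i$
\[
\pi\lambda|d_i|\le\frac{1+C\omega}2\int_{D^i}|\nabla v|^2,\qquad\Big|\int\phi\det\nabla v-\pi\sum_id_i\phi(w_i)\Big|\le\lambda^{-m}\Lip\phi .
\]
\item Without any restriction on $\mathcal E$, we have for $\phi\ge0$
\begin{equation}\label{2d}
\lambda\Big|\int\phi\det\nabla v\Big|\le\frac{1+C\omega}2\int\phi|\nabla v|^2+C\lambda^{-m}(1+\mathcal E)\Lip\phi .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Ad 1.: The estimates below have room to spare, so by approximation we may assume that $v$ is smooth. Note that $\sqrt2\,\eps\,e_\eps(v)\ge|1-|v|^2|\,|\nabla v|$.

Choose $R'\in(\frac32R,2R)$ such that the energy on $\partial D_{R'}$ is at most $C\lambda^{m+1}$. Then $|v|>1-\lambda^{-1}$ on this circle. Otherwise either $|v|\le1-\frac1{2\lambda}$ on the whole circle, or $|v|$ crosses the interval $[1-\frac1\lambda,1-\frac1{2\lambda}]$. In both cases the energy on the circle would be at least $c\,\eps^{-1}\lambda^{-2}$.

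By the coarea formula there is a regular value $s\in(1-\frac2\lambda,1-\frac1\lambda)$ of $|v|$ whose level set has length at most $C\eps\lambda^{m+2}$. So the compact set $\{|v|\le s\}\cap D_{R'}$ is covered by finitely many disjoint closed discs of total radius $r_0\le C\eps\lambda^{m+2}$. If the set is empty, no discs are needed. Otherwise dilate all discs about their centres by a common increasing factor. Whenever two of them meet, replace them by one disc which contains both and whose radius is the sum of their radii. Stop when the total radius is $r_1:=\lambda^{-2m-2}$.

Let $D^i$ be the final discs which meet $\overline{D_R}$. They lie in $D_{R'}$, and we set $d_i:=\deg(v,\partial D^i)$. On a circle of radius $\rho$ and degree $k$ which is swept out inside $D^i$, the integral of $\frac12|\nabla v|^2$ is at least $\pi s^2|k|/\rho$. At each stage the degrees of the discs inside $D^i$ add up to $d_i$. Hence
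\[
\frac12\int_{D^i}|\nabla v|^2\ge\pi s^2|d_i|\log\frac{r_1}{r_0}\ge\pi|d_i|(\lambda-C\log\lambda).
\]
Now let $\tilde v:=v/\max\{|v|,s\}$. Then $|j(v)-j(\tilde v)|\le C|1-|v|^2||\nabla v|$. So replacing $v$ by $\tilde v$ changes $\int\phi\det\nabla v$ by at most $C\eps\mathcal E\Lip\phi$. In $D_R$ the function $\det\nabla\tilde v$ vanishes outside the discs $D^i$. It is bounded by $|\nabla v|^2$, and its integral over $D^i$ is $\pi d_i$. Replacing $\phi$ by $\phi(w_i)$ on $D^i$ therefore costs at most $Cr_1\mathcal E\Lip\phi$.

Ad 2.: If $\mathcal E\le\lambda^{4m+2}$, use part 1 with exponent $4m+2$, and let $w_i$ be a minimum point of $\phi$ on $D^i$. Otherwise
\[
\lambda\Big|\int\phi\det\nabla v\Big|\le\lambda\Lip\phi\int_{D_R}|v||\nabla v|\le C\lambda\big(R\,\mathcal E^{1/2}+\eps\mathcal E\big)\Lip\phi\le C\lambda^{-m}\mathcal E\Lip\phi.\qedhere
\]
\end{proof}

We also need the sharp lower bound for a single planar vortex, which we quote from \cite{JSp,AP}; see also \cite{CJ}.

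\begin{thm}\label{core}
Let $\rho>0$, $\eps_k\to0$ and $v_k\in H^1(D_\rho;\C)$. Assume that $\int\phi\det\nabla v_k\to\pi\phi(0)$, uniformly for all $\phi$ with $\Lip\phi\le1$ and $\phi|_{\partial D_\rho}=0$. Then
\[
\liminf_{k\to\infty}\Big(E_{\eps_k}(v_k;D_\rho)-\pi\log\frac\rho{\eps_k}\Big)\ge\gamma .
\]
\end{thm}

For the rest of this section let $u\colon\R^n\to\C$ satisfy $E_\eps(u)\le\Lambda\lambda$ with a fixed $\Lambda$. Then
\begin{equation}\label{basic}
\|1-|u|^2\|_{L^2}\le C\eps\lambda^{1/2},\qquad|j|\le|\nabla u|+|1-|u|^2||\nabla u|,\qquad\int\Psi:J=\int j\cdot\di\Psi
\end{equation}
for Lipschitz skew fields $\Psi$ with compact support. Let $M=S+i\Psi$ be a bounded Hermitian matrix field whose imaginary part $\Psi$ has compact support. We define
\begin{equation}\label{Qdef}
Q[M]:=\frac1{2\pi}\int_{\R^n}\big(S:A+\lambda\,\Psi:J\big)\,\dd x,\qquad\cP:=\frac1\pi\int_{\R^n}\frac{(1-|u|^2)^2}{4\eps^2}\,\dd x .
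\end{equation}
Thus $E_\eps(u)=\pi(Q[\Id]+\cP)$, and $Q[i\Xi]=0$ if $\di\Xi=0$. On real matrix fields $Q$ is monotone. Despite the factor $\lambda$, it is almost monotone on Hermitian fields as well.

\begin{prop}\label{pos}
For every $m\ge1$ there is $C=C(m,n,\Lambda)$ with the following property. If $M=S+i\Psi\ge0$ is bounded and Lipschitz and $\Psi$ vanishes outside $B_\lambda$, then
\[
Q[M]\ge-C\omega\,Q[S]-C\lambda^{-m}\|M\|_{W^{1,\infty}}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: Constant matrices.} Let $k\ge1$, and let $\phi\ge0$ be Lipschitz and supported in a unit ball. Let $z\in\C^n$ with $|z|\le1$. After multiplication by a phase, the real and imaginary parts of $z$ are orthogonal. So in suitable coordinates the ball is $B_1$ and $z=(s_1,-is_2,0,\dots,0)$ with $s_1,s_2\in[0,1]$. Then
\[
2\pi\,Q[\phi zz^*]=\int\phi\big(s_1^2|\partial_1u|^2+s_2^2|\partial_2u|^2+2\lambda s_1s_2J_{12}\big).
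\]
Let $s_l':=\max\{s_l,\lambda^{-k}\}$. Apply \eqref{2d} with $R=\lambda^k$ to $w\mapsto u(s_1'w_1,s_2'w_2,x')$, multiply by $s_1's_2'$ and integrate over $|x'|\le1$. This gives
\[
2\lambda s_1's_2'\Big|\int\phi J_{12}\Big|\le(1+C\omega)\int\phi\big(s_1'^2|\partial_1u|^2+s_2'^2|\partial_2u|^2\big)+C\lambda^{1-k}\Lip\phi .
\]
We have $s_l^2\le s_l'^2\le s_l^2+\lambda^{-2k}$. By the spectral theorem it follows that
\begin{equation}\label{const}
Q[\phi M_0]\ge-C\omega\,Q[\phi\re M_0]-C\lambda^{1-k}\|\phi\|_{W^{1,\infty}}
\end{equation}
for constant matrices $0\le M_0\le\Id$. Now take $s_1=s_2=1$ and split a general $\phi$ into its positive and negative part. We obtain, for every entry of $J$ and every Lipschitz $\phi$ supported in a unit ball,
\begin{equation}\label{Jbound}
\Big|\int\phi J\Big|\le C\|\phi\|_{L^\infty}+C\lambda^{-k}\Lip\phi .
\end{equation}

\emph{Step 2: Freezing the coefficients.} We may assume $\|M\|_{W^{1,\infty}}\le1$. Let $(\phi_l)$ be a partition of unity subordinate to cubes of side $\lambda^{-q}$ with centres $x_l$, where $q:=m+n+1$. Put $M':=\sum_l\phi_lM(x_l)$. Then $|M-M'|\le C\lambda^{-q}$ and $\Lip(M-M')\le C$. Cover $B_{\lambda+1}$ by $C\lambda^n$ unit balls and use \eqref{Jbound}. This gives
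\[
|Q[M-M']|+|Q[S-\re M']|\le C\lambda^{n+1}(\lambda^{-q}+\lambda^{-k}).
\]
If $x_l\notin B_\lambda$, then $M(x_l)$ is real and $Q[\phi_lM(x_l)]\ge0$. To the remaining $C\lambda^{n(q+1)}$ terms we apply \eqref{const}. The claim follows if $k$ is chosen large enough.
\end{proof}

\begin{cor}\label{shift}
Let $M$ be as in Proposition~\ref{pos}, and let $\bv$ be a real vector field supported in a fixed ball $B_R$. Assume that the $W^{1,\infty}$-norms of $M$ and $\bv$ are bounded by a fixed power of $\log\lambda$. Then, uniformly in $u$, $M$ and $\bv$,
\[
Q[M]\ge\frac1{2\pi}\int S\bv\cdot(2j-\bv)-C\omega\,Q[S]-o(1).
\]
\end{cor}

\begin{proof}
Take a partition of unity subordinate to cubes of side $\lambda^{-1}$ with centres $x_l$, and keep the $C\lambda^n$ functions $\phi_l$ whose cubes meet $B_R$. Put $\bv_l:=\bv(x_l)$ and
\[
u_l:=u\exp\big(-i\,\eta(|x-x_l|)\,\bv_l\cdot(x-x_l)\big).
\]
Then $E_\eps(u_l)\le C\lambda$, and on the support of $\phi_l$
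\[
S:A(u_l)=S:A-S\bv_l\cdot(2j-|u|^2\bv_l),\qquad j(u_l)=j-|u|^2\bv_l .
\]
By \eqref{basic},
\[
\int\phi_l\Psi:(J(u_l)-J)=\int(1-|u|^2)\,\bv_l\cdot\di(\phi_l\Psi)=O(\eps^{1/2}).
\]
Apply Proposition~\ref{pos} with $m=n+2$ to each pair $(u_l,\phi_lM)$ and to $(u,(1-\sum\phi_l)M)$. The sum of these inequalities is
\[
Q[M]+C\omega\,Q[S]\ge\frac{1+C\omega}{2\pi}\sum_l\int\phi_l\,S\bv_l\cdot(2j-|u|^2\bv_l)-o(1).
\]
We have $\int_{B_{R+1}}|j|\le C\lambda^{1/2}$. So on the right we may replace $\bv_l$ by $\bv$, and both $|u|^2$ and $1+C\omega$ by $1$, at the cost of $o(1)$.
\end{proof}

\section{Construction of the Comparison Fields}\label{sec:constr}

From now on the assumptions of Theorem~\ref{main} hold. The quantities $j,J,A,Q,\cP$ refer to $u=u^\eps(t)$. By \eqref{adE} we have $E_\eps(u)\le\Lambda\lambda$ for all $t$. For a smooth, compactly supported skew field $\Psi(x,t)$ we set
\[
\cL\Psi:=i\partial_t\Psi+\nabla B+\nabla B^T,\qquad B:=\di\Psi .
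\]
Note that $\di B=0$. The following identity is the weak form of the vorticity equation, cf.\ \cite{Je02}.

\begin{lem}\label{evol}
The function $t\mapsto Q[i\Psi]$ is Lipschitz, and $\frac{\dd}{\dd t}Q[i\Psi]=Q[\cL\Psi]$.
\end{lem}

\begin{proof}
Let $g:=\eps^{-2}(|u|^2-1)u\in L^2_{loc}$, and let $u_s,g_s$ be mollifications in space. The mollified equation and $\di B=0$ give
\[
\lambda\int B\cdot\partial_tj(u_s)=2\int B\cdot\re\big((\bar g_s-\Delta\bar u_s)\nabla u_s\big)=2\int\nabla B:A(u_s)+2\int B\cdot\re(\bar g_s\nabla u_s).
\]
Integrate in time and let $s\to0$. The last term disappears, since $\re(\bar g\nabla u)$ is the gradient of $(1-|u|^2)^2/(4\eps^2)$. The claim follows from \eqref{basic}.
\end{proof}

\subsection{The Leading Order Term}\label{sec:lead}

All error terms will have the form $Q[M]$ with $M$ in the following class.

\begin{defn}[Remainder fields]
Let $\cR$ be the space of all smooth Hermitian matrix fields $M$ on $\R^n\times[0,T_0]$ which are equal to a constant real matrix outside a compact set and satisfy
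\[
Me=0\quad\text{on }\Gamma,\qquad e^*Me=O(d^2)\quad\text{near }\Gamma.
\]
\end{defn}

\begin{lem}\label{formulas}
Let $c,\kappa\in\R$, let $a$ be a smooth normal field on $\Gamma$, and let $\Psi=\xi\psi\,\Omega/\vartheta$ with
\[
\psi=c+(a\cdot y)\big(1-\tfrac12H\cdot y\big)-\kappa d^2 .
\]
Then $B=\di\Psi$ and $\cL\Psi$ satisfy
\begin{align}
B&=\Omega a+\tfrac12(a\cdot V)\,y-2\kappa\,\Omega y+O(d^2)&&\text{near }\Gamma,\label{Bexp}\\
e^*(\cL\Psi)e&=\partial_t(\psi/\vartheta)-B\cdot\nabla\log\vartheta&&\text{near }\Gamma,\label{Lee}\\
\bar e^*(\cL\Psi)e&=0&&\text{on }\Gamma,\label{Lshear}\\
\tau_i\cdot(\cL\Psi)e&=e\cdot\partial_{\tau_i}(\Omega a-cV)&&\text{on }\Gamma.\label{Ltilt}
\end{align}
\end{lem}

\begin{proof}
Formula \eqref{divpsi} involves only normal derivatives of $\psi$, and $\vartheta^{-1}=1+H\cdot y+O(d^2)$. Hence $B$ is normal and
\[
B=\Omega a+\tfrac12\Omega(a\otimes H-H\otimes a)y-2\kappa\Omega y+O(d^2).
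\]
Since $a\otimes H-H\otimes a=(a\cdot\Omega H)\Omega=-(a\cdot V)\Omega$, this is \eqref{Bexp}.

By \eqref{ee} and $\Omega:\partial_t\Omega=0$ we have $e^*(\cL\Psi)e=\partial_t(\psi/\vartheta)+\sN:\nabla B$. So \eqref{Lee} follows from \eqref{theta} and $\di B=0$.

Next, $\bar e^*(\cL\Psi)e=2e\cdot\partial_eB$. By \eqref{Bexp}, $\partial_eB$ is a multiple of $e$ on $\Gamma$. As $e\cdot e=0$, we get \eqref{Lshear}.

Finally, differentiating $\Omega\,DX_0=0$ in time gives $(\partial_t\Omega)\tau_i=-\Omega\,\partial_{\tau_i}V$ on $\Gamma$. Therefore $\tau_i\cdot i(\partial_t\Omega)e=-e\cdot\partial_{\tau_i}V$. Moreover $\tau_i\cdot\partial_eB=0$ and $e\cdot\partial_{\tau_i}B=e\cdot\partial_{\tau_i}(\Omega a)$. This proves \eqref{Ltilt}.
\end{proof}

\begin{rem}
The factor $1-\frac12H\cdot y$ was chosen to obtain \eqref{Lshear}, which says that $B$ has no shear in the normal planes. Without it, $Q[\cL\Psi]$ would contain a term which is linear in the anisotropy of the vortex. Such a term is controlled only by the square root of the excess energy, and the Gronwall arguments below would fail.
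\end{rem}

Let $\Phi=\xi g\,\Omega$, with $g=\psi/\vartheta$, be the field of Lemma~\ref{formulas} for $c=1$ and $a=-H$. For $\kappa=0$ we would have $g=1+O(d^2)$. We fix $\kappa$ so large that $g\le1-d^2$. Then we decrease $\delta$, once and for all, so that $g>0$ in $\{d\le2\delta\}$. We define
\[
P:=\Id-i\Phi,\qquad F(t):=Q[P]+\cP=\frac1\pi E_\eps(u^\eps(t))-Q[i\Phi].
\]

\begin{prop}\label{calib}\
\begin{enumerate}
\item We have $P\in\cR$, $P\ge\hat d^2\,\Id$ and $P\ge\xi\sT$. For every $M\in\cR$ there is $K>0$ with $-KP\le M\le KP$.
\item We have $\cL\Phi\in\cR$. On $\Gamma$ we have $\di\Phi=V$ and $\sN:\re\cL\Phi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Ad 1.: In $\{d\le2\delta\}$ the matrix $P$ has the eigenvalue $1-\xi g\ge d^2$ on $e$, the eigenvalue $1+\xi g\ge1$ on $\bar e$, and the eigenvalue $1$ on tangent vectors. Elsewhere $P=\Id$. This gives the first three claims. If $M\in\cR$ and $z=se+z'$ with $e^*z'=0$, then
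\[
|z^*Mz|\le C\big(d^2|s|^2+d|s||z'|+|z'|^2\big)\le C\,z^*Pz .
\]

Ad 2.: Here $\Omega a=V$ and $a\cdot V=0$. So the last two claims follow from \eqref{Bexp}, and the right-hand side of \eqref{Ltilt} vanishes. By \eqref{divpsi} we have $B\cdot\nabla\psi=0$. Hence \eqref{Lee} becomes
\[
e^*(\cL\Phi)e=(\partial_t+g^{-1}B\cdot\nabla)(g-1).
\]
The vector field $\partial_t+g^{-1}B\cdot\nabla$ is tangent to $\Gamma$, and $g-1=O(d^2)$. So this expression is $O(d^2)$. Together with \eqref{Lshear} we obtain $\cL\Phi\in\cR$.
\end{proof}

\subsection{The Height Function}

The \emph{height function} $h^\eps_t$ is the distribution on $\Gamma_t$ which acts on smooth normal fields by
\[
\langle h_t^\eps,a\rangle:=Q[i\Psi_a]=\frac\lambda{2\pi}\int\Psi_a:J(u^\eps(t)).
\]
It is a first moment of the vorticity around $\Gamma_t$, multiplied by $\lambda$. For a smooth normal field $a$ on $\Gamma$ put
\[
a':=D_t^\perp a+(\Delta^\perp+\cK)\Omega a .
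\]
Since $X_0$ preserves the measure on $\Gamma_t$, equation \eqref{heq} is equivalent to
\begin{equation}\label{hweak}
\frac{\dd}{\dd t}\int_{\Gamma_t}h\cdot a=\int_{\Gamma_t}h\cdot a'+\int_{\Gamma_t}a\cdot(\bb+c_0V)\qquad\text{for all }a.
\end{equation}
The height function solves the same equation with a source which depends on $u^\eps$.

\begin{prop}\label{height}
For every smooth normal field $a$ on $\Gamma$ there is $M_a\in\cR$ with $\re M_a=\re\cL\Psi_a$ such that
\begin{equation}\label{heps}
\frac{\dd}{\dd t}\langle h^\eps_t,a\rangle=\langle h^\eps_t,a'\rangle+Q[M_a].
\end{equation}
Moreover, there are $M^\sigma\in\cR$ with $\re M^\sigma=\re\cL\Psi^\sigma$ and $\frac{\dd}{\dd t}Q[i\Psi^\sigma]=Q[M^\sigma]$. The fields $M_a$ and $M^\sigma$ do not depend on $\eps$.
\end{prop}

\begin{proof}
We use Lemma~\ref{formulas} with $c=\kappa=0$. Then $\psi/\vartheta=(a\cdot y)(1+\frac12H\cdot y+O(d^2))$. From $\sN\partial_ty=-V$ and $H\cdot V=0$ we get
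\[
\partial_t(\psi/\vartheta)=-(a\cdot V)\big(1+\tfrac12H\cdot y\big)+y\cdot D_t^\perp a+O(d^2).
\]
By \eqref{Bexp}, \eqref{theta} and $\Omega a\cdot H=a\cdot V$,
\[
-B\cdot\nabla\log\vartheta=(a\cdot V)\big(1+\tfrac12H\cdot y\big)+y\cdot\cK\Omega a+O(d^2).
\]
Write $b_i:=\sN\partial_{\tau_i}(\Omega a)$ on $\Gamma$. Then \eqref{Lee}--\eqref{Ltilt} give
\begin{equation}\label{LPsia}
e^*(\cL\Psi_a)e=y\cdot(D_t^\perp a+\cK\Omega a)+O(d^2),\qquad(\cL\Psi_a)e=\sum_i(e\cdot b_i)\tau_i\quad\text{on }\Gamma.
\end{equation}

We remove the last term by adding a divergence free skew field. Let
\[
Y:=\sum_i(y\cdot b_i)\tau_i,\qquad\Xi_{kl}:=\sum_m\partial_m\big(\xi\,(Y_m\Omega_{kl}+Y_k\Omega_{lm}+Y_l\Omega_{mk})\big).
\]
$Y$ does not depend on the choice of the frame $(\tau_i)$. The bracket is totally antisymmetric in $k,l,m$, so $\Xi$ is skew and $\di\Xi=0$. Since $\partial_{\tau_i}y$ is tangential, we have $\di Y=y\cdot\Delta^\perp\Omega a+O(d^2)$. On $\Gamma$ we have $Y=0$ and $\partial_mY_k=\sum_i(\tau_i)_k(b_i)_m$. Hence
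\[
\Xi=\sum_i(\tau_i\otimes\Omega b_i-\Omega b_i\otimes\tau_i),\qquad i\,\Xi e=-\sum_i(e\cdot b_i)\tau_i\qquad\text{on }\Gamma.
\]
Near $\Gamma$ we have $\Omega Y=0$, and the normal derivatives of $\Omega$ vanish. So the second and third term in $\Xi$ do not contribute to $\Xi:\Omega$, and
\[
e^*(i\Xi)e=\tfrac12\,\Xi:\Omega=\di Y=y\cdot\Delta^\perp\Omega a+O(d^2).
\]
Finally, $\Psi_{a'}$ vanishes on $\Gamma$ and $e^*(i\Psi_{a'})e=a'\cdot y+O(d^2)$. Together with \eqref{LPsia} this shows that
\[
M_a:=\cL\Psi_a+i\Xi-i\Psi_{a'}\in\cR .
\]
Now \eqref{heps} follows from Lemma~\ref{evol} and $Q[i\Xi]=0$.

For the second claim, note that $\di\partial_t\Psi^\sigma=0$ near $\Gamma$. On $\Gamma^\sigma_t$ we have $\frac12\partial_t\Psi^\sigma:\Omega=\partial_t(1/\vartheta)=-H\cdot V=0$. So Lemma~\ref{decomp} gives $\partial_t\Psi^\sigma=\Xi^\sigma+\Theta^\sigma$ with $\di\Xi^\sigma=0$ and $i\Theta^\sigma\in\cR$. The field $\re\cL\Psi^\sigma$ vanishes near $\Gamma$. Hence we can take $M^\sigma:=\re\cL\Psi^\sigma+i\Theta^\sigma$.
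\end{proof}

\subsection{A First Estimate of the Vorticity and the Velocity}

The expected limit of $F$ is
\[
F_*(t):=\frac1\pi\big(W(\Gamma_t)+\gamma|\Gamma_t|\big).
\]
By \eqref{adJ} and $\Omega h_0\cdot V=-H\cdot h_0$, we have $Q[i\Phi]=\lambda|\Gamma_0|-\int_{\Gamma_0}H\cdot h_0+o(1)$ at $t=0$. Hence \eqref{adE}, the energy inequality and Lemma~\ref{evol} give
\begin{equation}\label{Fineq}
F(t)\le F_*(0)+o(1)-\int_0^tQ[\cL\Phi]\,\dd s\qquad\text{for all }t\in[0,T_0].
\end{equation}

\begin{prop}\label{first}
The following estimates hold uniformly in $t\in[0,T_0]$.
\begin{enumerate}
\item $|F|+Q[\hat d^2\Id]+Q[\xi\sT]\le C\log\lambda$, and $|Q[M]|\le C_M\log\lambda$ for every $M\in\cR$.
\item For all smooth skew fields $\Psi$ which vanish outside $B_\lambda$,
\[
\Big|\int\Psi:J-\pi\int_{\Gamma_t}\Psi:\Omega\Big|\le C\omega^{1/2}\|\Psi\|_{C^2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
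Ad 1.: We have $\omega Q[\Id]\le C\log\lambda$. Apply Proposition~\ref{pos} to the nonnegative fields $P$, $P-\hat d^2\Id$, $P-\xi\sT$ and $KP\pm M$. This gives $F\ge Q[P]\ge-C\log\lambda$. It also bounds $Q[\hat d^2\Id]$, $Q[\xi\sT]$ and $|Q[M]|$ by a constant times $F+C\log\lambda$. Using this for $M=\cL\Phi$ in \eqref{Fineq}, we obtain $F\le C\log\lambda$ from Gronwall's inequality.

Ad 2.: By \eqref{adJ} we have $Q[i\Psi^\sigma]=\lambda|\Gamma_0^\sigma|+o(1)$ at $t=0$. Proposition~\ref{height} and part 1 then give $Q[i\Psi^\sigma]=\lambda|\Gamma_t^\sigma|+O(\log\lambda)$. Let $\|\Psi\|_{C^2}\le1$ and decompose $\Psi$ as in Lemma~\ref{decomp}. Then $\pm i(\Psi_a+\Theta)\le C\hat d\,\Id$. Proposition~\ref{pos} and the Cauchy--Schwarz inequality yield
\[
|Q[i(\Psi_a+\Theta)]|\le CQ[\hat d\,\Id]+C\le C(\lambda\log\lambda)^{1/2}.
\]
Multiplying by $2\pi/\lambda$ proves the claim.
\end{proof}

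The current contains sound waves, which disappear after averaging over very short times. An interval $I\subset[0,T_0]$ will be called \emph{admissible} if $|I|\ge\lambda^{-2}$.

\begin{lem}\label{current}
Let $\zeta$ be a smooth vector field supported in $B_R\times[0,T_0]$, and let $I$ be admissible. Then
\[
\Big|\fint_I\int\zeta\cdot(j-j_*)\,\dd x\,\dd t\Big|\le C_R\,\omega^{1/2}\|\zeta\|_{C^2(\R^n\times[0,T_0])}.
\]
\end{lem}

\begin{proof}
Let $\|\zeta\|_{C^2}\le1$. Write $\zeta=\nabla\phi+\di\Psi$ with $\phi:=-G*\di\zeta$ and $\Psi_{lk}:=G*(\partial_l\zeta_k-\partial_k\zeta_l)$. These functions are bounded in $C^2$. At infinity $\phi,\partial_t\phi,\Psi$ are $O(|x|^{1-n})$, and $\nabla\phi,\nabla\Psi$ are $O(|x|^{-n})$. Let $\eta_\lambda:=\eta(|x|/\lambda)$.

The field $\zeta-\nabla(\eta_\lambda\phi)-\di(\eta_\lambda\Psi)$ vanishes in $B_{\lambda/2}$ and has norm $O(\lambda^{-n/2})$ in $L^2\cap L^\infty$. By \eqref{basic} it contributes $O(\lambda^{-1})$. The field $\di(\eta_\lambda\Psi)$ contributes $O(\omega^{1/2})$, by \eqref{jstar} and Proposition~\ref{first}.2.

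Finally, $\di j_*=0$, and \eqref{GP} implies $2\di j=\lambda\,\partial_t(1-|u|^2)$. Both $\phi$ and $\partial_t\phi$ are bounded in $L^2(\R^n)$. An integration by parts in time therefore shows that $\nabla(\eta_\lambda\phi)$ contributes $O(\eps\lambda^{3/2}/|I|)$.
\end{proof}

\section{Estimates for the Remainder Terms}\label{sec:rem}

\subsection{The Structure of the Remainder Terms}

Let $M=S+i\Psi\in\cR$, and put $\alpha_M:=\frac12\,\sN:S$ on $\Gamma$. From $Me=0$ and \eqref{ee} we get $\sN M\sN=2\alpha_M\,\bar e\bar e^*$ on $\Gamma$, and hence $\sN S\sN=\alpha_M\sN$. By \eqref{jexp} it follows that $S:j_*\otimes j_*=\alpha_Md^{-2}+O(d^{-1}|\log d|)$. Therefore the limit
\begin{equation}\label{Qstar}
Q_*[M]:=\lim_{r\to0}\Big(\frac1{2\pi}\int_{\{d>r\}}S:j_*\otimes j_*+(\log r+c_0)\int_{\Gamma_t}\alpha_M\Big)
\end{equation}
exists uniformly in $t$. It depends only on $\re M$. We will show that it is the limit of $Q[M]$ after averaging in time.

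\begin{lem}\label{values}
We have $F_*=Q_*[P]+\frac12|\Gamma_t|$ and
\[
Q_*[\cL\Phi]=-\frac{\dd F_*}{\dd t},\qquad Q_*[M_a]=\int_{\Gamma_t}a\cdot(\bb+c_0V),\qquad Q_*[M^\sigma]=0 .
\]
\end{lem}

\begin{proof}
The first identity follows from $\re P=\Id$ and the definitions of $W$ and $c_0$. In the other three cases the real part is $\nabla B+\nabla B^T$ with $\di B=0$. By Lemma~\ref{stress}.1, the value of $Q_*$ is then $\int_{\Gamma_t}(-\Omega B)\cdot(\bb+c_0V)$. On $\Gamma$ the field $-\Omega B$ equals $-H$, $a$ and $0$, respectively. In the first case we also use $H\cdot V=0$ and Lemma~\ref{stress}.2.
\end{proof}

\subsection{A Sharp Lower Bound}

The error in Proposition~\ref{pos} is of order $\log\lambda$. The next theorem reduces it to $o(1)$. The idea is to slice along discs which are adapted to $M$, in such a way that $M$ dominates the standard planar Ginzburg--Landau energy on each disc.

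\begin{thm}\label{sharp}
Let $M=S+i\Psi\in\cR$ with $M\ge P$, let $\alpha:=\alpha_M$, and let $\beta>0$ be a constant. Then, uniformly for all admissible intervals $I$,
\[
\fint_I\big(Q[M]+\beta\cP\big)\,\dd t\ge\fint_I\Big(Q_*[M]+\frac12\int_{\Gamma_t}\alpha\Big(1+\log\frac\beta\alpha\Big)\Big)\dd t-o(1).
\]
\end{thm}

\begin{proof}
On $\Gamma$ we have $2\alpha=\bar e^*M\bar e\ge2$. Steps 1 to 4 are carried out at a fixed time, and all estimates in them are uniform in $t$.

\emph{Step 1: Choice of the slices.} Since $M\ge P$, the kernel of $M$ on $\Gamma$ is $\C e$. So near $\Gamma$ the smallest eigenvalue $\mu$ of $M$ is simple, and it has a smooth unit eigenvector $e_M$ with $e_M=e$ on $\Gamma$. Moreover $\mu\ge d^2$.

On $\Gamma$ put $z:=M\bar e/(2\alpha)$. Then $e^*z=0$ and $\bar e^*z=1$. Hence $\sqrt2\,z=X_1+iX_2$ with real vectors $X_l$ satisfying $\sN X_l=\nu_l$. We identify $w\in\R^2$ with $w_1+iw_2$. There are smooth complex functions $a_1,a_2$ on $\Gamma$ such that
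\[
e_M(p+w_1X_1+w_2X_2)^*z(p)=a_1w+a_2\bar w+O(|w|^2).
\]
Define real functions $q_1,q_2$ by $q_1+iq_2:=-a_1w\bar w-\frac12a_2\bar w^2$, and let
\[
X(p,w):=p+w_1X_1+w_2X_2+q_1\nu_1+q_2\nu_2,\qquad Z:=\tfrac1{\sqrt2}(\partial_{w_1}+i\partial_{w_2})X .
\]
Then $e(p)^*(Z-z)=\partial_{\bar w}(q_1+iq_2)=-a_1w-a_2\bar w$. Therefore
\begin{equation}\label{orth}
e_M(X)^*Z=O(|w|^2).
\end{equation}
For small $|w|$ the map $X$ is a diffeomorphism onto a neighbourhood of $\Gamma_t$, and we use $(p,w)$ as coordinates there. Its Jacobian determinant is $\mathcal J=1+O(|w|)$, and $d=|w|(1+O(|w|))$. Put
\[
M_0:=2\alpha(p)\,\mathcal J^{-1}ZZ^* .
\]
On $\Gamma$ we have $M_0e=0$ and $M_0\bar e=M\bar e$. Thus $(M-M_0)\sN=0$ there. We claim that
\begin{equation}\label{M0}
M_0\le(1+C|w|)M .
\end{equation}
Outside $\Gamma$ the Cauchy--Schwarz inequality gives $ZZ^*\le(Z^*M^{-1}Z)M$. Write $M^{-1}=\mu^{-1}e_Me_M^*+M^+$, where $M^+$ is the inverse of $M$ on the orthogonal complement of $e_M$. The matrix $M^+$ is smooth up to $\Gamma$. By \eqref{orth} we have $\mu^{-1}|e_M^*Z|^2=O(|w|^2)$. On $\Gamma$,
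\[
Z^*M^+Z=\frac{\bar e^*M\bar e}{4\alpha^2}=\frac1{2\alpha}.
\]
Hence $2\alpha\,Z^*M^{-1}Z=1+O(|w|)$, and \eqref{M0} follows.

\emph{Step 2: Reduction to the slices.} Let
\[
r:=(\log\lambda)^{-2},\qquad\chi:=\eta(|w|/r),\qquad\theta:=1-C_1r .
\]
We choose $C_1$ so large that $\theta M_0\le M$ and $\theta\le\mathcal J$ on the support of $\chi$. The field $M_1:=\chi(M-\theta M_0)$ is nonnegative. Since $(M-M_0)\sN=0$ on $\Gamma$, it satisfies $\re M_1\le C(\xi\sT+r\Id)$. By Proposition~\ref{first},
\[
\omega\,Q[\re M_1]\le C(\omega+r)\log\lambda=o(1).
\]
So Proposition~\ref{pos} gives $Q[M_1]\ge-o(1)$.

Let $v_p(w):=u(X(p,w))$, which is in $H^1(D_{2r})$ for almost every $p$. By the chain rule,
\[
Q[\chi M_0]=\frac1\pi\int_{\Gamma_t}\alpha\int\chi\big(\tfrac12|\nabla v_p|^2-\lambda\det\nabla v_p\big)\,\dd w .
\]
Define $\eps_p:=\eps\,(\alpha(p)/\beta)^{1/2}$ and
\[
f(p):=\int\chi\det\nabla v_p\,\dd w,\qquad\mathcal X(p):=\int\chi\,e_{\eps_p}(v_p)\,\dd w-\lambda f(p).
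\]
We have shown that
\begin{equation}\label{reduced}
Q[\chi M]+\beta\cP\ge\frac\theta\pi\int_{\Gamma_t}\alpha\,\mathcal X-o(1).
\end{equation}

\emph{Step 3: Most slices have degree one.} We claim that
\begin{equation}\label{degree}
\|f-\pi\|_{L^1(\Gamma_t)}\le\lambda^{-1/4}.
\end{equation}
Let $\mathbf J:=\frac12\sum J_{kl}\,\dd x^k\wedge\dd x^l$. This form is closed, and $\mathbf J\wedge\Theta^\flat=\frac12\Theta:J\,\dd x$ for every skew field $\Theta$. Let $\mathsf p$ be the map $X(p,w)\mapsto p$. For smooth $\phi$ on $\Gamma_t$ we have
\[
\int_{\Gamma_t}\phi f=\int\mathbf J\wedge\chi\,\mathsf p^*(\phi\,\vol).
\]
First let $\phi$ be the characteristic function of $\Gamma_t^\sigma$. Proposition~\ref{first}.2 shows that the mean value of $f$ on $\Gamma_t^\sigma$ is $\pi+O(r^{-2}\omega^{1/2})$.

Next let $Y$ be a smooth tangential field on $\Gamma_t$. Since $\mathbf J$ is closed,
\[
\int_{\Gamma_t}f\di_{\Gamma_t}Y=-\int\mathbf J\wedge\dd\chi\wedge\mathsf p^*\iota_Y\vol=\int\Theta_Y:J
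\]
with a skew field $\Theta_Y$. This field is supported in $\{r/4\le d\le2r\}$. It satisfies $|\Theta_Y|\le Cr^{-1}\|Y\|_{L^\infty}$ and $\Lip\Theta_Y\le Cr^{-2}\|Y\|_{C^1}$. In particular $\pm i\Theta_Y\le Cr^{-3}\|Y\|_{L^\infty}\hat d^2\Id$. Propositions~\ref{pos} and \ref{first} give the first of the following two bounds, and $|J|\le|\nabla u|^2$ gives the second:
\[
\Big|\int\Theta_Y:J\Big|\le Cr^{-3}\big(\omega\|Y\|_{L^\infty}+\lambda^{-3}\|Y\|_{C^1}\big),\qquad\Big|\int\Theta_Y:J\Big|\le Cr^{-1}\lambda\|Y\|_{L^\infty}.
\]
Now let $\phi$ be smooth with $|\phi|\le2$ and mean value zero on each component. Then $Y:=\nabla\Delta_{\Gamma_t}^{-1}\phi$ is bounded in $C^{1/2}$. Mollifying at the scale $\lambda^{-4}$, we write $Y=Y_1+Y_2$ with
\[
\|Y_1\|_{L^\infty}\le C,\qquad\|Y_1\|_{C^1}\le C\lambda^2,\qquad\|Y_2\|_{L^\infty}\le C\lambda^{-2}.
\]
We use the first bound for $Y_1$ and the second for $Y_2$, and obtain $|\int\phi f|\le Cr^{-3}\omega$. By duality, the $L^1$-distance of $f$ from its mean value on each component is at most $Cr^{-3}\omega$. This proves \eqref{degree}.

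\emph{Step 4: The lower bound near $\Gamma$.} Let
\[
\mathcal E(p):=E_\eps(v_p;D_{2r}),\qquad\mathcal E_2(p):=\int_{D_{2r}}|w|^2|\nabla v_p|^2\,\dd w .
\]
Then $\int_{\Gamma_t}\mathcal E\le C\lambda$, and $\int_{\Gamma_t}\mathcal E_2\le C\log\lambda$ by Proposition~\ref{first}. We call $p$ \emph{good} if
\[
\mathcal E(p)\le\lambda^2,\qquad\mathcal E_2(p)\le\lambda^{1/2},\qquad|f(p)-\pi|\le1 .
\]
By \eqref{degree}, the set $\mathcal B$ of the remaining points has measure at most $C\lambda^{-1/4}$. Inequality \eqref{2d} implies $\mathcal X\ge-C|f|\log\lambda-\lambda^{-2}(1+\mathcal E)$ almost everywhere. Using \eqref{degree} again, we get
\begin{equation}\label{bad}
\int_{\mathcal B}\alpha\,\mathcal X\ge-C\lambda^{-1/4}\log\lambda .
\end{equation}

Put $\ell_r:=-\int_{1/2}^1\eta'(\rho)\log(\rho r)\,\dd\rho$. We claim that, uniformly for good $p$,
\begin{equation}\label{good}
\mathcal X(p)\ge\pi\ell_r+\gamma+\frac\pi2\log\frac\beta{\alpha(p)}-o(1).
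\end{equation}
It suffices to prove this along an arbitrary sequence $\eps\to0$ with corresponding times and good points. We may assume $\mathcal X(p)\le\lambda$. Then $\frac12\int\chi|\nabla v_p|^2\le(\pi+2)\lambda$.

Apply Lemma~\ref{discs}.1 with $R=r$ and $m=2$. A disc with $d_i\ne0$ carries Dirichlet energy at least $\lambda$. By the bound for $\mathcal E_2$, it lies in $\{|w|\le C\lambda^{-1/4}\}$, where $\chi=1$. Since $\pi+2<2\pi$, it follows that $\sum|d_i|\le1$. On the other hand $f(p)=\pi\sum d_i+O(\lambda^{-2}r^{-1})$ and $|f(p)-\pi|\le1$. So exactly one degree is nonzero, and it equals $1$. In particular $\lambda f(p)=\pi\lambda+o(1)$.

Since $\lambda^{-1/4}/r\to0$, the functions $w\mapsto v_p(rw)$ satisfy the assumption of Theorem~\ref{core} for each $\rho\le1$. We apply it with the parameter $\eps_p/r\to0$ and obtain
\[
\liminf\Big(E_{\eps_p}(v_p;D_{\rho r})-\pi\log\frac{\rho r}{\eps_p}\Big)\ge\gamma\qquad\text{for all }\rho\in[\tfrac12,1].
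\]
The case $\rho=\frac12$ shows that the bracket is bounded below uniformly in $\rho$. We integrate against the probability measure $-\eta'(\rho)\,\dd\rho$ and use Fatou's lemma. Since $\log(1/\eps_p)=\lambda+\frac12\log(\beta/\alpha)$, this proves \eqref{good}.

Both $r\ell_r$ and $\lambda^{-1/4}\ell_r$ tend to zero. So \eqref{reduced}, \eqref{bad} and \eqref{good} give
\begin{equation}\label{inner}
Q[\chi M]+\beta\cP\ge\int_{\Gamma_t}\alpha\Big(\ell_r+\frac\gamma\pi+\frac12\log\frac\beta\alpha\Big)-o(1).
\end{equation}

\emph{Step 5: The lower bound away from $\Gamma$.} We have $0\le(1-\chi)S\le Cr^{-2}\hat d^2\Id$. Hence $\omega\,Q[(1-\chi)S]=o(1)$ by Proposition~\ref{first}. Fix a large $R$ and let
\[
\bv:=\big(1-\eta(4d/r)\big)\,\eta(|x|/R)\,j_* .
\]
The first factor equals $1$ on the support of $1-\chi$. The $C^2$-norms of $\bv$ and $\chi$ in $(x,t)$ are bounded by a power of $\log\lambda$. We apply Corollary~\ref{shift} to $(1-\chi)M$ and then Lemma~\ref{current} to $\zeta=(1-\chi)S\bv$. This yields
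\begin{align*}
\fint_IQ[(1-\chi)M]\,\dd t&\ge\frac1{2\pi}\fint_I\int(1-\chi)\,S\bv\cdot(2j_*-\bv)\,\dd x\,\dd t-o(1)\\
&\ge\frac1{2\pi}\fint_I\int(1-\chi)\,S:j_*\otimes j_*\,\dd x\,\dd t-CR^{2-n}-o(1).
\end{align*}
The difference $\chi-\eta(d/r)$ is $O(r)$ and is supported in $\{r/4\le d\le2r\}$. So replacing $\chi$ by $\eta(d/r)$ changes the last integral by $O(r)$. Moreover $1-\eta(d/r)=-\int\eta'(\rho)\,1_{\{d>\rho r\}}\,\dd\rho$. Using \eqref{Qstar} and the fact that $R$ is arbitrary, we conclude that
\[
\fint_IQ[(1-\chi)M]\,\dd t\ge\fint_I\Big(Q_*[M]-(\ell_r+c_0)\int_{\Gamma_t}\alpha\Big)\dd t-o(1).
\]
We add the mean value of \eqref{inner} over $I$. Since $\gamma/\pi-c_0=\frac12$, the theorem follows.
\end{proof}

\subsection{Convergence of the Remainder Terms}

\begin{thm}[Remainder Terms]\label{remainder}
We have $F(t)\le F_*(t)+o(1)$ uniformly in $t\in[0,T_0]$. For every $M\in\cR$,
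\begin{equation}\label{Qconv}
\fint_I\big(Q[M]-Q_*[M]\big)\,\dd s\to0\qquad\text{and}\qquad\int_0^t\big(Q[M]-Q_*[M]\big)\,\dd s\to0,
\end{equation}
uniformly for admissible intervals $I$ and for $t\in[0,T_0]$.
\end{thm}

\begin{proof}
Let $\mathcal D:=F-F_*$. By Proposition~\ref{calib} there is $K$ such that $KP+\cL\Phi\ge P$, and this field has $\alpha\equiv K$. We apply Theorem~\ref{sharp} to it with $\beta=K$. By Lemma~\ref{values},
\[
\int_0^t\big(K\mathcal D+Q[\cL\Phi]-Q_*[\cL\Phi]\big)\,\dd s\ge-o(1)
\]
uniformly for $t\ge\lambda^{-2}$. For smaller $t$ the same holds, because the integrand is $O(\log\lambda)$ by Proposition~\ref{first}. Now \eqref{Fineq} and Lemma~\ref{values} give
\[
\mathcal D(t)\le o(1)-\int_0^t\big(Q[\cL\Phi]-Q_*[\cL\Phi]\big)\,\dd s\le o(1)+K\int_0^t\mathcal D\,\dd s .
\]
Gronwall's inequality, which needs no sign condition on $\mathcal D$, yields $\mathcal D\le o(1)$ uniformly in $t$.

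Now let $M\in\cR$, and let $K$ be any number so large that $KP\pm M\ge P$. We apply Theorem~\ref{sharp} to $KP\pm M$ with $\beta=K$. Here $\alpha=K\pm\alpha_M$. From $\log(1+s)\le s$ we get
\[
\alpha\Big(1+\log\frac K\alpha\Big)\ge(K\pm\alpha_M)\Big(1\mp\frac{\alpha_M}K\Big)=K-\frac{\alpha_M^2}K .
\]
Consequently
\[
\pm\fint_I\big(Q[M]-Q_*[M]\big)\,\dd s\ge-K\fint_I\mathcal D\,\dd s-\frac{C_M}K-o(1)\ge-\frac{C_M}K-o(1).
\]
Letting first $\eps\to0$ and then $K\to\infty$ proves the first part of \eqref{Qconv}. The second part follows, again using Proposition~\ref{first} for $t<\lambda^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas~\ref{expansion} and \ref{schr}, the solution $h$ of \eqref{heq}--\eqref{heq0} exists and is smooth.

\emph{Step 1: Convergence of the height function.} Let $\mathcal S$ be the Fr\'echet space of smooth normal fields $a$ on $\Gamma$ with $a'=0$. For $a\in\mathcal S$ we subtract \eqref{hweak} from \eqref{heps} and use Lemma~\ref{values}:
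\[
\langle h_t^\eps,a\rangle-\int_{\Gamma_t}h\cdot a=\langle h_0^\eps,a\rangle-\int_{\Gamma_0}h_0\cdot a+\int_0^t\big(Q[M_a]-Q_*[M_a]\big)\,\dd s .
\]
By \eqref{adJ} at $t=0$ and by \eqref{Qconv}, the right-hand side tends to zero uniformly in $t$.

For any sequences $\eps_k\to0$ and $t_k\in[0,T_0]$, the left-hand sides are therefore continuous linear functionals on $\mathcal S$ which tend to zero pointwise. By the Banach--Steinhaus theorem they tend to zero uniformly on bounded subsets of $\mathcal S$, since these are relatively compact. Now let $a$ be an arbitrary smooth normal field on $\Gamma$. By Lemma~\ref{schr}, for each $t$ there is an element of $\mathcal S$ which agrees with $a$ at time $t$, and these elements form a bounded set. Hence
\begin{equation}\label{hconv}
\langle h^\eps_t,a\rangle\to\int_{\Gamma_t}h\cdot a\qquad\text{uniformly in }t.
\end{equation}

\emph{Step 2: The vorticity.} Let $\Psi$ be a smooth skew field with compact support. Lemma~\ref{decomp} gives
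\[
Q[i\Psi]=\sum_\sigma c_\sigma Q[i\Psi^\sigma]+\langle h_t^\eps,a\rangle+Q[i\Theta],\qquad a=-\Omega\di\Psi,\quad i\Theta\in\cR .
\]
By Proposition~\ref{height}, Lemma~\ref{values}, \eqref{Qconv} and \eqref{adJ} at $t=0$, we have $Q[i\Psi^\sigma]=\lambda|\Gamma_t^\sigma|+o(1)$ uniformly in $t$.

Since $Q_*[i\Theta]=0$, the mean values of $Q[i\Theta]$ over intervals of length $\lambda^{-2}$ tend to zero uniformly. By Lemma~\ref{evol} and \eqref{basic}, the function $t\mapsto Q[i\Theta]$ has Lipschitz constant at most $C\lambda^{3/2}$. So $Q[i\Theta]\to0$ uniformly in $t$. Together with \eqref{hconv} and $h\cdot a=\Omega h\cdot\di\Psi$, we obtain
\[
Q[i\Psi]=\frac\lambda2\int_{\Gamma_t}\Psi:\Omega+\int_{\Gamma_t}\Omega h\cdot\di\Psi+o(1)
\]
uniformly in $t$. This is \eqref{adJ}.

\emph{Step 3: The energy and the velocity.} The choice $\Psi=\Phi(\cdot,t)$ and Theorem~\ref{remainder} give
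\[
\frac1\pi E_\eps(u^\eps(t))=F(t)+Q[i\Phi]\le F_*(t)+\lambda|\Gamma_t|-\int_{\Gamma_t}H\cdot h+o(1),
\]
which is \eqref{adE}. Finally, let $\phi\ge0$ be smooth with compact support in $(\R^n\times[0,T_0])\setminus\Gamma$. Then $\phi\,\Id\in\cR$, so \eqref{Qconv} yields $\iint\phi|\nabla u^\eps|^2\to\iint\phi|j_*|^2$. By Lemma~\ref{current} and \eqref{basic},
\[
\iint\phi\,|\nabla u^\eps-iu^\eps j_*|^2=\iint\phi\big(|\nabla u^\eps|^2-2j\cdot j_*+|u^\eps|^2|j_*|^2\big)\to0 .
\]
This proves \eqref{strong}.
\end{proof}

\end{document}
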